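\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\mm}{\mathfrak{M}}
\newcommand{\pO}{{\partial\Omega}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Boundary value problems and gradient weighted norm inequalities for the $p$-Laplacian in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The regularity and Neumann problems for the $p$-Laplacian, $1<p<\infty$, are solved on every bounded Lipschitz domain with connected boundary, with $L^q$ bounds for the nontangential maximal function of the gradient. The range is $p-1<q<p+\varepsilon$ for the Neumann problem and $\max\{1,p-1\}<q<p+\varepsilon$ for the regularity problem. For $p=2$ these are theorems of Jerison--Kenig, Verchota and Dahlberg--Kenig. We deduce weighted gradient estimates for $p$-Laplace type equations with coefficients of small mean oscillation, with no smallness of the Lipschitz constant. The unweighted estimate holds for $p\le q\le\max\{p+1,np/(n-1)\}$. All upper exponents, and the lower exponent for the Neumann problem, are optimal.
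\end{abstract}

\section{Introduction}

\subsection*{Perspective and description of main results}

This paper is about gradient bounds on a bounded Lipschitz domain $\Omega\subset\RR^n$ whose Lipschitz constant may be large. Our starting point is the Dirichlet problem
\begin{equation}\label{pde}
\dv\big(\langle\bA\nabla u,\nabla u\rangle^{\frac{p-2}{2}}\bA\nabla u\big)=\dv(|\ff|^{p-2}\ff)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\pO,
\end{equation}
where $1<p<\infty$ and the matrix $\bA(x)$ is measurable and symmetric, with
\begin{equation}\label{ell}
\lambda|\xi|^2\le\langle\bA(x)\xi,\xi\rangle\le\Lambda|\xi|^2 .
\end{equation}
For $p=2$, Adimurthi, Mengesha and Phuc \cite{AMP} proved the estimate
\begin{equation}\label{wcz}
\int_\Omega|\nabla u|^qw\,dx\le C\int_\Omega|\ff|^qw\,dx
\end{equation}
for all $1<q<\infty$ and $w\in A_q$, provided that $\bA$ has small mean oscillation and $\pO$ has a small Lipschitz constant. For $p\ne2$, $q>p$ and $w\in A_{q/p}$, the estimate is also known when the boundary is sufficiently flat \cite{KZ,MP}. We ask what remains true without flatness.

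For the Laplacian the answer has two parts. The first is that the problems
\begin{equation}\label{bvp}
\Delta_pu=0\ \text{ in }\Omega,\qquad\text{with}\quad u=g\quad\text{or}\quad|\nabla u|^{p-2}\partial_\nu u=h\quad\text{on }\pO,
\end{equation}
called the regularity problem and the Neumann problem, are solvable for $p=2$ with the nontangential maximal function $N(\nabla u)$ in $L^q(\pO)$, $1<q<2+\varepsilon$. This is due to Jerison and Kenig \cite{JK1} for $q=2$, and to Verchota \cite{Ve} and Dahlberg and Kenig \cite{DK} in general. The second part is the theorem of Jerison and Kenig \cite{JK2}: \eqref{wcz} holds with $w=1$ for $3/2\le q\le3$, and for $4/3\le q\le4$ in the plane. Shen \cite{Sh1,Sh2} extended it to VMO coefficients and to weights.

Much less is known for $p\neq2$. The estimate \eqref{wcz} holds with $w=1$ for $q$ slightly above $p$ \cite{KK}. Savar\'e \cite{Sa} proved Besov regularity of solutions with sufficiently regular right-hand sides. The closest work is that of Lewis and Nystr\"om \cite{LN}. They showed that the gradient of a \emph{positive} $p$-harmonic function \emph{vanishing} on a portion of $\pO$ has nontangential limits there, and that $N(\nabla u)\in L^q$ locally for some $q>p$. We know of no earlier $L^q$ theory for \eqref{bvp} with general data. The linear proofs use harmonic measure, layer potentials and superposition of atoms, none of which is available. Moreover, Fatou's theorem fails for bounded $p$-harmonic functions even in a half-plane \cite{Wo,Le}.

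We prove that the theory for the gradient nevertheless holds for every $p$. The main results, Theorems \ref{thmR} and \ref{thmN}, give unique solutions of \eqref{bvp} with
\begin{align*}
\|N(\nabla u)\|_{L^q(\pO)}&\le C\|\nabla_Tg\|_{L^q(\pO)}, &\max\{1,p-1\}&<q<p+\varepsilon,\\
\|N(\nabla u)\|_{L^q(\pO)}^{p-1}&\le C\|h\|_{L^{q/(p-1)}(\pO)}, &p-1&<q<p+\varepsilon.
\end{align*}
These ranges reach well below the natural exponent $p$, and the solutions may have infinite energy. Theorem \ref{thmW} then gives \eqref{wcz}, with suitable weights, up to and slightly beyond the exponent
\[
p^\#=\max\Big\{p+1,\ \frac{np}{n-1}\Big\}.
\]
For $p=2$ this is $3$ if $n\ge3$ and $4$ if $n=2$. Theorem \ref{thmS} shows that $p^\#$ is optimal for all $n$ and $p$. We do not claim that the lower exponent for the regularity problem is optimal, and we do not treat \eqref{wcz} for $q<p$.

\subsection*{Discussion on the approach}

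A Rellich estimate compares the tangential and conormal derivatives at the exponent $p$. We obtain it from the domain variations used in \cite{Sa}. Two further steps are needed.

The first is to pass from the boundary to the interior. We bound a sharp maximal function of $u$ at a boundary point by maximal functions of the two Cauchy data at that point (Lemma \ref{point}). Linear estimates of this kind appear in \cite{KP}. Our proof is a blow-up argument in the style of \cite{Si}. A limit with zero Cauchy data extends by zero to an entire $p$-harmonic function of linear growth, and must therefore vanish. The shape of the limiting boundary plays no role, which is why flatness is not needed.

The second is to go below $q=p$ without adding solutions. We spread the large part of the Neumann datum into a bounded density, while changing the trace only on a small set (Lemma \ref{bal}). This is a one-sided boundary version of the penalized comparison functions used by De Filippis, Kuusi and Mingione \cite{DKM} for interior second order estimates. For the regularity problem we use the same construction to trap $u$ between two Neumann solutions that touch it on most of $\pO$. The trapping rests on the Wolff potential bound of Kilpel\"ainen and Mal\'y \cite{KM}.

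The passage from boundary estimates to \eqref{wcz} follows Shen's linear argument \cite{Sh1} and the good-$\lambda$ method of \cite{CP,AM}.

\subsection*{Organization of the paper}

Section \ref{sec2} states the results and Section \ref{sec3} lists the known facts we use. Section \ref{sec4} reduces Theorems \ref{thmR} and \ref{thmN} to a priori estimates. These are proved for $q\ge p$ in Section \ref{sec5} and for $q<p$ in Section \ref{sec6}. Section \ref{sec7} proves the weighted estimate. The examples are in Appendix \ref{app}.

\section{Notations and statement of main results}\label{sec2}

\subsection{Notations}

Throughout, $n\ge2$, $1<p<\infty$, $p'=p/(p-1)$ and $a(\xi)=|\xi|^{p-2}\xi$. A function is $p$-harmonic if it is a continuous $W^{1,p}_{loc}$ weak solution of $\dv a(\nabla u)=0$. A \emph{graph domain} is a set $D=\{x_n>\Gamma(x')\}$ with $\|\nabla\Gamma\|_\infty\le L$.

\begin{defn}
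A bounded domain $\Omega$ is $(L,\mathfrak K)$-Lip if, in each ball of radius $\mathfrak K$ centered on $\pO$, it coincides with a rotated graph domain. The matrix $\bA$ is $(\delta,\mathfrak K)$-BMO if its mean oscillation on $\Omega\cap B_r(x)$ is less than $\delta$ for all $x\in\overline\Omega$ and $r<\mathfrak K$.
\end{defn}

From now on $\Omega$ is $(L,\mathfrak K)$-Lip, with $L$ arbitrary, and $\pO$ is connected. We write $\sigma$ for surface measure, $\nu$ for the outer normal, $\nabla_T$ for the tangential gradient and $\|\cdot\|_q$ for the (quasi)norm of $L^q(\pO)$. For a boundary point $x$ we let $\Omega_r(x)=\Omega\cap B_r(x)$ and $D_r(x)=D\cap B_r(x)$, and $\Delta_r(x)$ is the part of the boundary in $B_r(x)$. The uncentered maximal operators on the boundary and on $\RR^n$ are $M$ and $\mm$. With $d(X)=\dist(X,\pO)$ and a fixed large aperture $\vartheta$,
\[
N(F)(x)=\sup\{|F(X)|:\ X\in\Omega,\ |X-x|<\vartheta\,d(X)\}.
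\]
Nontangential (n.t.) limits are taken in these regions.

A Sobolev function and its trace are denoted by the same letter. A $p$-harmonic $u\in W^{1,p}(\Omega)$ has \emph{conormal derivative} $h\in L^{p'}(\pO)$ if
\[
\int_\Omega a(\nabla u)\cdot\nabla\varphi\,dx=\int_\pO h\varphi\,d\sigma\qquad\text{for all }\varphi\in W^{1,p}(\Omega).
\]
The local notion uses $\varphi$ supported in a ball. Fix $\kappa>1$ so close to $1$ that
\begin{equation}\label{gamma}
\gamma:=\kappa(p-1)<\min\Big\{p,\ \frac{n(p-\kappa)}{n-1}\Big\}.
\end{equation}
For a boundary point $x$ we define a maximal function of Calder\'on type by
\[
\Phi_x(r)=\frac1r\Big(\fint_{\Omega_r(x)}|u-u(x)|^\gamma\Big)^{1/\gamma},\qquad u^\sharp_R(x)=\sup_{0<r\le R}\Phi_x(r),\qquad u^\sharp(x)=\sup_{r>0}\Phi_x(r),
\]
and likewise in $D$.

The class $A_s$ is the Muckenhoupt class. We write $w\in RH_s$ if $(\fint_Bw^s)^{1/s}\le C\fint_Bw$ for all balls $B$.

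The letter $K$ denotes an enlargement factor that depends only on $n$ and $L$ and may grow from line to line. The radius $r_0$ is a small multiple of $\mathfrak K$, below which $\Omega$ can be replaced by a graph domain. In local statements $C$ and $c$ depend only on $n,p,L$. In global ones they may also depend on $\Omega$, $\vartheta$ and $q$.

\subsection{Statements of main results}

There is $\varepsilon=\varepsilon(n,p,L)>0$ for which the next two theorems hold.

\begin{theorem}[Regularity problem]\label{thmR}
Let $\max\{1,p-1\}<q<p+\varepsilon$ and $g\in W^{1,q}(\pO)$. There is a unique $p$-harmonic function $u$ in $\Omega$ such that $N(\nabla u)\in L^q(\pO)$ and $u\to g$ n.t.\ almost everywhere. Its gradient has n.t.\ limits almost everywhere, and
\[
\|N(\nabla u)\|_q\le C\|\nabla_Tg\|_q .
\]
\end{theorem}

\begin{theorem}[Neumann problem]\label{thmN}
Let $p-1<q<p+\varepsilon$, and let $h\in L^{q/(p-1)}(\pO)$ have mean zero. There is a $p$-harmonic function $u$ in $\Omega$, unique up to a constant, such that $N(\nabla u)\in L^q(\pO)$ and $a(\nabla u)\cdot\nu=h$ almost everywhere in the sense of n.t.\ limits. It satisfies
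\begin{equation}\label{estN}
\|N(\nabla u)\|_q^{p-1}\le C\|h\|_{q/(p-1)} .
\end{equation}
\end{theorem}

In both theorems uniqueness holds in the larger class $N(\nabla u)\in L^{p-1}(\pO)$.

\begin{theorem}\label{thmW}
There is $p_0=p_0(n,p,L,\lambda,\Lambda)>p^\#$ with the following property. Let $p<q<p_0$ and $w\in A_{q/p}\cap RH_{(p_0/q)'}$. There is $\delta>0$ such that, if $\bA$ satisfies \eqref{ell} and is $(\delta,\mathfrak K)$-BMO, then for every $\ff\in L^q_w(\Omega;\RR^n)$ the solution $u\in W^{1,p}_0(\Omega)$ of \eqref{pde} satisfies \eqref{wcz}. The number $\delta$ depends only on $n,p,q,L,\lambda,\Lambda$ and the constants of $w$. The constant $C$ depends also on $\Omega$.
\end{theorem}

\begin{theorem}\label{thmS}
Let $n\ge2$ and $1<p<\infty$.
\begin{enumerate}
\item[(i)] For each $q>p$, the existence assertion of Theorem \ref{thmR} fails in some Lipschitz domain, and so does that of Theorem \ref{thmN}.
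\item[(ii)] The estimate \eqref{estN} fails for $q=p-1$ in every Lipschitz domain.
\item[(iii)] For each $q>p^\#$ there are a Lipschitz domain and $\ff\in L^\infty$ such that the solution of \eqref{pde} with $\bA=\mathbb I$ has $\nabla u\notin L^q(\Omega)$.
\end{enumerate}
\end{theorem}

\section{Preliminaries}\label{sec3}

\paragraph{Interior estimates \cite{Di,HKM}.} There is $\alpha\in(0,1)$ such that, if $u$ is $p$-harmonic in $B_r$ and $b\in\RR$, then
\begin{equation}\label{int}
\sup_{B_{r/2}}\Big(\frac{|u-b|}r+|\nabla u|\Big)+r^\alpha[\nabla u]_{C^\alpha(B_{r/2})}\le\frac Cr\Big(\fint_{B_r}|u-b|^\gamma\Big)^{1/\gamma}.
\end{equation}
With $b=0$, the bound for $\sup|u|$ also holds for nonnegative subsolutions. Letting $r\to\infty$ gives Liouville's theorem: an entire $p$-harmonic function with $\fint_{B_r}|u|^\gamma=O(r^\gamma)$ is affine. It also follows from \eqref{int} that
\begin{equation}\label{Nsharp}
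N(\nabla u)\le Cu^\sharp,\qquad |\nabla u(x+se_n)|\le Cu^\sharp_R(y)\quad\text{for }y\in\Delta_s(x),\ s\le R/4 .
\end{equation}

\paragraph{Boundary estimates \cite{HKM,KK}.} Let $v\in W^{1,p}(D_{2r})$ solve \eqref{pde} with $\ff=0$ in $D_{2r}$ and vanish on $\Delta_{2r}$. There are $\alpha>0$ and $\tilde p>p$, depending on $n,p,L,\lambda,\Lambda$, such that
\begin{equation}\label{bdry}
\sup_{X\in D_r}\frac{|v(X)|}{r^{1-\alpha}\dist(X,\partial D)^\alpha}+\Big(\fint_{D_r}|\nabla v|^{\tilde p}\Big)^{1/\tilde p}\le C\Big(\fint_{D_{2r}}|\nabla v|^p\Big)^{1/p}.
\end{equation}
The bound for $\nabla v$ also holds in interior balls.

\paragraph{Poincar\'e inequalities on the boundary \cite{HK}.} Let $g\in W^{1,1}(\pO)$ and $G=M(|\nabla_Tg|)$. Then
\begin{equation}\label{poin}
\begin{gathered}
\fint_{\Delta_r(x)}|g-g_{\Delta_r(x)}|\le Cr\inf_{\Delta_r(x)}G,\qquad\fint_{\Delta_r(x)}|g-g(x)|\le Cr\,G(x),\\
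|g(x)-g(y)|\le C|x-y|\,(G(x)+G(y))
\end{gathered}
\end{equation}
for almost all $x,y$, and for all $x,y$ if $g$ is continuous. The first two bounds involve only $\nabla_Tg$ on $\Delta_{Kr}(x)$.

\paragraph{Variational solutions.} For $g\in W^{1,p}(\pO)$, and for $h\in L^{p'}(\pO)$ of mean zero, minimization gives a $p$-harmonic $u\in W^{1,p}(\Omega)$ with trace $g$, respectively with conormal derivative $h$. It satisfies
\begin{equation}\label{energy}
\|\nabla u\|_{L^p(\Omega)}\le C\|\nabla_Tg\|_p,\qquad\text{respectively}\qquad\|\nabla u\|_{L^p(\Omega)}^{p-1}\le C\|h\|_{p'} .
\end{equation}

\begin{lemma}\label{wolff}
Let $z\in W^{1,p}(\Omega)$ be $p$-harmonic with conormal derivative $h\in L^{p'}$. For almost every $x\in\pO$, and every $r\le r_0$ such that $h\ge0$ on $\Delta_r(x)$,
\[
z(x)\ge\inf_{\Omega_r(x)}z+c\int_0^{r/K}\Big(\fint_{\Delta_\rho(x)}h\Big)^{\frac1{p-1}}d\rho .
\]
\end{lemma}

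\begin{proof}
Flatten the boundary by $y\mapsto(y',y_n+\Gamma(y'))$ and reflect $z$ evenly. The result solves $-\dv\mathcal A(y,\nabla z)=\mu$ in a ball of radius $cr$. Here $\mathcal A$ has the form in \eqref{pde} with a measurable elliptic matrix, and $\mu\ge0$ is carried by the hyperplane and has density comparable to $h$.

For a nonnegative $\mathcal A$-superharmonic function $v$ in $B_{3s}(x)$ with Riesz measure $\mu$, one has
\[
v(x)\ge c\int_0^s\big(\rho^{p-n}\mu(B_\rho(x))\big)^{\frac1{p-1}}\,\frac{d\rho}\rho ;
\]
see \cite{KM} and \cite[Chapter 21]{HKM}. Apply this to $z$ minus its infimum. At almost every $x$ the trace is a Lebesgue value of the reflected function, so it dominates the lower semicontinuous representative.
\end{proof}

\section{Proof of Theorems \ref{thmR} and \ref{thmN} based on a priori estimates}\label{sec4}

\begin{theorem}\label{apriori}
Let $u\in W^{1,p}(\Omega)$ be $p$-harmonic.
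\begin{enumerate}
\item[(i)] If $u$ has a Lipschitz trace $g$, then $\|u^\sharp\|_q\le C\|\nabla_Tg\|_q$ for $\max\{1,p-1\}<q<p+\varepsilon$.
\item[(ii)] If $u$ has a bounded conormal derivative $h$, then $\|u^\sharp\|_q^{p-1}\le C\|h\|_{q/(p-1)}$ for $p-1<q<p+\varepsilon$.
\end{enumerate}
\end{theorem}

This is proved in Sections \ref{sec5} and \ref{sec6}. We also need a Fatou theorem for the gradient.

\begin{lemma}\label{fatou}
If $u$ is $p$-harmonic in $\Omega$, then $u$ and $\nabla u$ have n.t.\ limits at almost every point where $N(\nabla u)<\infty$.
\end{lemma}

\begin{proof}
Let $E$ be a compact subset of $\{N(\nabla u)\le t\}$ in a small coordinate patch. The union of the cones $\{y_n-x_n>2(1+L)|y'-x'|\}$, $x\in E$, is a Lipschitz graph domain $D'$, and $|\nabla u|\le t$ in $D'$ near $E$. At almost every point of $E$ the domains $D'$ and $\Omega$ have the same tangent plane, so $D'$ contains the tip of the approach region. It therefore suffices to work in $D'$.

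There $u$ is Lipschitz. Since $a(\nabla u)$ is bounded and divergence free, $u$ has a bounded conormal derivative $h$. Let $x$ be a point where $\partial D'$ and the trace of $u$ are differentiable, and which is a Lebesgue point of $h$ and $\nu$. As $s\mapsto a(\nabla_Tu(x)+s\nu(x))\cdot\nu(x)$ is an increasing bijection of $\RR$, exactly one vector $\xi$ has tangential part $\nabla_Tu(x)$ and satisfies $a(\xi)\cdot\nu(x)=h(x)$.

The functions $(u(x+\rho y)-u(x))/\rho$ are uniformly Lipschitz. By \eqref{int}, every sequence $\rho\to0$ has a subsequence along which they converge in $C^1_{loc}$ of the tangent half-space. The limit is Lipschitz and $p$-harmonic, with trace $\xi\cdot y$ and conormal derivative $h(x)$. Extended by $\xi\cdot y$ to the other half-space, it is $p$-harmonic in $\RR^n$. By Liouville's theorem it equals $\xi\cdot y$. Hence $\nabla u\to\xi$ nontangentially at $x$.
\end{proof}

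\begin{proof}[Proof of Theorems \ref{thmR} and \ref{thmN}]
By \cite[Theorem 1.12]{Ve} there are smooth domains $\Omega^j\uparrow\Omega$ with the following property. Their boundaries are parametrized over $\pO$ by points of the approach regions, the Jacobians are uniformly bounded, and the points, Jacobians and normals converge almost everywhere.

Let $u$ be $p$-harmonic with $N(\nabla u)\in L^{p-1}$. Let $\varphi$ be bounded and locally Lipschitz in $\Omega$, with n.t.\ limits almost everywhere. The field $a(\nabla u)$ is continuous and divergence free, so Lemma \ref{fatou} and dominated convergence give
\begin{equation}\label{green}
\lim_{j\to\infty}\int_{\Omega^j}a(\nabla u)\cdot\nabla\varphi\,dx=\int_\pO\varphi\,a(\nabla u)\cdot\nu\,d\sigma .
\end{equation}

\emph{Uniqueness.} Let $u,v$ be two solutions of either problem in this class. Apply \eqref{green} to both with $\varphi=\max\{-k,\min\{u-v,k\}\}$ and subtract. The boundary term vanishes in either case, so
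\[
\int_{\{|u-v|<k\}}(a(\nabla u)-a(\nabla v))\cdot\nabla(u-v)\,dx=0\qquad\text{for all }k.
\]
Hence $\nabla u=\nabla v$.

\emph{Existence for the regularity problem.} Take Lipschitz $g_k\to g$ in $W^{1,q}$ and almost everywhere, and let $u_k$ be the variational solutions. By Theorem \ref{apriori} and \eqref{int}, a subsequence converges in $C^1_{loc}(\Omega)$ to a $p$-harmonic $u$. Define $u^\sharp$ using the boundary value $g(x)$. By Fatou's lemma, $u^\sharp\le\liminf u_k^\sharp$ almost everywhere, so $\|u^\sharp\|_q\le C\|\nabla_Tg\|_q$. By \eqref{int}, $u\to g(x)$ n.t.\ wherever $u^\sharp(x)<\infty$. The estimate follows from \eqref{Nsharp}.

\emph{Existence for the Neumann problem.} Take bounded $h_k$ of mean zero converging to $h$ in $L^{q/(p-1)}$. Normalize the variational solutions $u_k$ to vanish at a fixed interior point. Again a subsequence converges in $C^1_{loc}$, and the limit $u$ satisfies \eqref{estN}. Since $\|\nabla u_k\|_{L^q(\Omega)}\le C\|N(\nabla u_k)\|_q$ and $q>p-1$, we have $a(\nabla u_k)\to a(\nabla u)$ in $L^1(\Omega)$. Thus $\int_\Omega a(\nabla u)\cdot\nabla\varphi=\int_\pO h\varphi$ for $\varphi\in C^\infty(\RR^n)$. By \eqref{green}, $a(\nabla u)\cdot\nu=h$ almost everywhere.
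\end{proof}

\section{Local boundary estimates}\label{sec5}

In this section $D$ is a graph domain with $0\in\partial D$. Balls are centered at $0$ unless a center is shown. In Lemmas \ref{rellich} and \ref{local}, $u$ is assumed to satisfy one of two conditions on the boundary part of its domain:
\begin{enumerate}
\item[(D)] its trace is in $W^{1,p}$, and then we put $f=|\nabla_Tu|$;
\item[(N)] it has a conormal derivative $h\in L^{p'}$, and then we put $f=|h|^{1/(p-1)}$.
\end{enumerate}

\subsection{A Rellich estimate}

\begin{lemma}\label{rellich}
Let $u\in W^{1,p}(D_{Kr})$ be $p$-harmonic and satisfy (D) or (N). Then both conditions hold on $\Delta_r$, and
\[
\fint_{\Delta_r}\big(|\nabla_Tu|^p+|h|^{p'}\big)\le C\fint_{D_{Kr}}|\nabla u|^p+C\fint_{\Delta_{Kr}}f^p .
\]
\end{lemma}

\begin{proof}
Take $r=1$, and let $E=\int_{D_3}|\nabla u|^p$ and $Q=E+\int_{\Delta_K}f^p$. Choose $\eta\in C_c^\infty(B_3)$ with $0\le\eta\le1$ and $\eta=1$ on $B_2$. For small $t>0$, the map $\Psi_t(x)=x+t\eta(x)e_n$ is a diffeomorphism that sends $D$ into $D$ and has $\nabla\Psi_t=\mathbb I+O(t)$. Let $S_t=D\setminus\Psi_t(D)$. This set has vertical thickness at most $t$, and exactly $t$ above $\Delta_2$. We claim that
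\begin{equation}\label{strip}
\int_{S_t}|\nabla u|^p\le CtQ .
\end{equation}

In case (D), put $\bar g(x)=u(x',\Gamma(x'))$. Let $v=u\circ\Psi_t^{-1}$ in $\Psi_t(D)$ and $v=\bar g$ in $S_t$. Then $v-u\in W_0^{1,p}(D_3)$, and $\int_{D_3}|\nabla v|^p\le E+CtQ$. By convexity the function
\[
\tfrac1p|\nabla v|^p-\tfrac1p|\nabla u|^p-a(\nabla u)\cdot\nabla(v-u)
\]
is nonnegative. By the equation, its integral over $D_3$ is at most $CtQ$. On $S_t$ it is at least $c|\nabla u|^p-C|\nabla\bar g|^p$. This gives \eqref{strip}.

In case (N), $u$ minimizes $\frac1p\int_{D_3}|\nabla v|^p-\int_{\Delta_3}hv$ among functions that equal $u$ outside $B_3$. For $v=u\circ\Psi_t$ we have
\[
\int_{D_3}|\nabla v|^p\le E-\int_{S_t}|\nabla u|^p+CtE,\qquad\|v-u\|_{L^p(\Delta_3)}\le Ct^{1/p'}\|\nabla u\|_{L^p(S_t)} .
\]
Minimality and Young's inequality give \eqref{strip}.

By \eqref{strip}, there is a sequence $s\to0$ along which the functions $x\mapsto u(x+se_n)$ satisfy $\int_{\Delta_1}|\nabla_T\,\cdot\,|^p\le CQ$. They converge to the trace in $L^p$, so $\int_{\Delta_1}|\nabla_Tu|^p\le CQ$. Next let $\varphi\in C_c^\infty(B_1)$ and $\chi_t=(1-(x_n-\Gamma(x'))/t)_+$. By the equation and \eqref{strip},
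\[
\Big|\int_Da(\nabla u)\cdot\nabla\varphi\Big|=\lim_{t\to0}\Big|\int_Da(\nabla u)\cdot\nabla(\chi_t\varphi)\Big|\le CQ^{1/p'}\|\varphi\|_{L^p(\Delta_1)} .
\]
So $h$ exists on $\Delta_1$ and $\int_{\Delta_1}|h|^{p'}\le CQ$.
\end{proof}

\subsection{A pointwise estimate by the Cauchy data}

Suppose $u$ has conormal derivative $h$, and let $\phi\in C^1(\RR)$ be bounded, with $\phi'$ positive and bounded. Testing with $\eta^p\phi(u)$, where $\eta\ge0$ is a cutoff, and using Young's inequality gives
\begin{equation}\label{cacc}
\int\eta^p|\nabla u|^p\phi'(u)\,dx\le C\int|\nabla\eta|^p\frac{|\phi(u)|^p}{\phi'(u)^{p-1}}\,dx+2\|\phi\|_\infty\int\eta^p|h|\,d\sigma .
\end{equation}

The next lemma uses only the $L^1$ size of $h$, and only the size of the trace on most of the boundary. Both features are needed in Section \ref{sec6}.

\begin{lemma}\label{point}
There are $\delta_0\in(0,\frac12)$ and $C$, depending on $n,p,L$, with the following property. Let $u\in W^{1,p}(D_R)$ be $p$-harmonic with conormal derivative $h\in L^{p'}(\Delta_R)$. Let $b\in\RR$ and $t>0$, and suppose that for all $0<r\le R$
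\begin{equation}\label{hyp}
\fint_{\Delta_r}|h|\le t^{p-1},\qquad\sigma\{y\in\Delta_r:|u(y)-b|>tr\}\le\delta_0\,\sigma(\Delta_r).
\end{equation}
Then $\Phi(r)=r^{-1}(\fint_{D_r}|u-b|^\gamma)^{1/\gamma}$ satisfies
\[
\sup_{0<r\le R}\Phi(r)\le C\,(t+\Phi(R)).
\]
\end{lemma}

\begin{proof}
We may take $b=0$. If the lemma is false, there are $D^k,u_k,h_k,t_k,R_k$ satisfying \eqref{hyp} with $\delta_0=1/k$, for which $\sup\Phi_k>k(t_k+\Phi_k(R_k))$. Let $r_k$ be the largest radius at which $\Phi_k=k(t_k+\Phi_k(R_k))$. Rescale the variable and the function so that $r_k=1$ and $\Phi_k(1)=1$. Then
\[
\Phi_k\le1\ \text{ on }[1,R_k],\qquad t_k\le1/k .
\]
Also $R_k\to\infty$, because $1\le CR_k^{1+n/\gamma}\Phi_k(R_k)\le CR_k^{1+n/\gamma}/k$.

Along a subsequence, the graphs $\Gamma_k$ converge locally uniformly to the graph of a domain $D$. By \eqref{int} we may assume that $u_k\to u$ in $C^1_{loc}(D)$. All bounds below hold on each fixed ball, uniformly in $k$.

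\emph{Step 1: the limit has zero Cauchy data.} Use \eqref{cacc} with $\phi'(s)=(1+|s|)^{-\kappa}$ and $\phi(0)=0$. Since $\kappa(p-1)=\gamma$, it bounds $\int|\nabla u_k|^p(1+|u_k|)^{-\kappa}$. As $p-\kappa<\gamma$, the functions
\[
U_k=(1+|u_k|)^{1-\kappa/p}-1
\]
are bounded in $W^{1,p}$. By Sobolev's inequality, $u_k$ is bounded in $L^{n(p-\kappa)/(n-1)}$. So by \eqref{gamma} the functions $|u_k|^\gamma$ are equi-integrable. The same holds for $|\nabla u_k|^{p-1}$, because for every set $S$
\[
\int_S|\nabla u_k|^{p-1}\le\Big(\int_S\frac{|\nabla u_k|^p}{(1+|u_k|)^\kappa}\Big)^{1/p'}\Big(\int_S(1+|u_k|)^\gamma\Big)^{1/p}.
\]
Vitali's theorem now shows that $u$ satisfies $\Phi(1)=1$ and $\Phi\le1$ on $[1,\infty)$. Since $h_k\to0$ in $L^1_{loc}$, it also gives
\begin{equation}\label{zeroN}
\int_Da(\nabla u)\cdot\nabla\varphi=0\qquad\text{for all }\varphi\in C_c^\infty(\RR^n).
\end{equation}
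After flattening the boundaries, $U_k$ converges weakly in $W^{1,p}$ of each half ball, so the traces converge in $L^p_{loc}$. By \eqref{hyp} they tend to zero in measure. Hence $(1+|u|)^{1-\kappa/p}-1$ has zero trace on $\partial D$.

\emph{Step 2: the limit has locally finite energy.} Suppose that $u\in L^{m+p}_{loc}(\overline D)$ with $m+p\ge\gamma$. Note that $m>-1$. For $j\ge1$ define $\phi_j$ by $\phi_j(0)=0$ and
\[
\phi_j'(s)=\min\{(1+|s|)^m,\ j^{m+\kappa}(1+|s|)^{-\kappa}\}.
\]
Then $|\phi_j(s)|\le C\min\{1+|s|,j\}^{m+1}$, and therefore
\[
\frac{|\phi_j(s)|^p}{\phi_j'(s)^{p-1}}\le C\min\{1+|s|,j\}^{m+p-\gamma}(1+|s|)^\gamma\le C(1+|s|)^{m+p},
\]
with $C$ independent of $j$. Apply \eqref{cacc} to $u_k$ and $\phi_j$. Let $k\to\infty$, using Fatou's lemma on the left and the equi-integrability of $|u_k|^\gamma$ on the right. Then let $j\to\infty$. We obtain $|\nabla u|^p(1+|u|)^m\in L^1_{loc}(\overline D)$. By Sobolev's inequality, $u\in L_{loc}^{(m+p)n/(n-1)}(\overline D)$.

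Starting from $m+p=\gamma$, finitely many steps give $u\in L^p_{loc}(\overline D)$. The case $m=0$ then gives $u\in W^{1,p}_{loc}(\overline D)$.

\emph{Step 3.} By Steps 1 and 2, the extension of $u$ by zero lies in $W^{1,p}_{loc}(\RR^n)$. By \eqref{zeroN} it is $p$-harmonic in $\RR^n$. It grows at most linearly, so it is affine. It vanishes below the graph, so it is zero. This contradicts $\Phi(1)=1$.
\end{proof}

\subsection{Estimates at and above the natural exponent}

\begin{lemma}\label{local}
There is $\varepsilon=\varepsilon(n,p,L)>0$ with the following property. If $u\in W^{1,p}(D_{KR})$ is $p$-harmonic and satisfies (D) or (N), then for $p\le q\le p+\varepsilon$
\begin{equation}\label{locest}
\Big(\fint_{\Delta_R}(u^\sharp_R)^q\Big)^{1/q}\le C\Big(\fint_{D_{KR}}|\nabla u|^p\Big)^{1/p}+C\Big(\fint_{\Delta_{KR}}f^q\Big)^{1/q}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{The case $q=p$.} By Lemma \ref{rellich}, both $\nabla_Tu$ and $h$ are controlled on a large multiple of $\Delta_R$. Extend them by zero outside it. By \eqref{poin} and Chebyshev's inequality, \eqref{hyp} holds at almost every $x\in\Delta_R$ with $b=u(x)$ and with any
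\[
t>t(x):=CM(|\nabla_Tu|)(x)+M(|h|)(x)^{1/(p-1)}.
\]
Let $\mathcal E$ be the first term on the right of \eqref{locest}. The Poincar\'e and trace inequalities give $\Phi_x(R)\le C(t(x)+\mathcal E)$. So Lemma \ref{point} gives $u_R^\sharp(x)\le C(t(x)+\mathcal E)$. Now use the boundedness of $M$ on $L^p$ and on $L^{p'}$.

\emph{The case $q>p$.} Let $W=u_R^\sharp$, which is in $L^p(\Delta_{3R})$ by the first case. Fix $m$ with $p(n-1)/n<m<p$. Let $x_1\in\Delta_{2R}$ and $r\le R/K$, and put $I=(\fint_{\Delta_{Kr}(x_1)}W^m)^{1/m}$.

By \eqref{Nsharp}, at points $x+se_n\in D_r(x_1)$ we have
\[
|\nabla u(x+se_n)|^p\le CW(x)^m\big((r/s)^{(n-1)/m}I\big)^{p-m}.
\]
Since $(n-1)(p-m)<m$, integration in $x$ and $s$ gives
\begin{equation}\label{solid}
\fint_{D_r(x_1)}|\nabla u|^p\le CI^p .
\end{equation}

Next let $x,y\in\Delta_r(x_1)$ and $r\le\rho\le R$. As $D_\rho(x)\subset D_{3\rho}(y)$, we have
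\[
\Phi_x(\rho)\le C\Phi_y(3\rho)+C\frac{|u(x)-u(y)|}r\le C\big(\Phi_y(3\rho)+\Phi_x(r)+\Phi_y(3r)\big).
\]
For radii between $R$ and $3R$, Poincar\'e's inequality bounds $\Phi_y$ by $C(\Phi_y(R)+\mathcal E)$. Hence
\[
W(x)\le C\big(u^\sharp_r(x)+W(y)+\mathcal E\big).
\]
Choose $y$ with $W(y)\le CI$. Apply the case $q=p$ at scale $r$, and then \eqref{solid} at scale $Kr$. With a larger $K$, this gives
\[
\Big(\fint_{\Delta_r(x_1)}W^p\Big)^{1/p}\le C\Big(\fint_{\Delta_{Kr}(x_1)}W^m\Big)^{1/m}+C\Big(\fint_{\Delta_{Kr}(x_1)}(f+\mathcal E)^p\Big)^{1/p}.
\]
Gehring's lemma \cite[Chapter 6]{Gi}, applied in the variable $x'$, yields \eqref{locest}.
\end{proof}

\begin{corollary}\label{global}
Let $u\in W^{1,p}(\Omega)$ be $p$-harmonic and satisfy (D) or (N) on $\pO$. Then both conditions hold, and
\[
\|\nabla_Tu\|_p^p+\|h\|_{p'}^{p'}\le C\|f\|_p^p,\qquad\|u^\sharp\|_q\le C\|f\|_q\quad\text{for }p\le q\le p+\varepsilon.
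\]
\end{corollary}

\begin{proof}
Cover $\pO$ by balls of radius $r_0$, and use Lemmas \ref{rellich} and \ref{local} together with \eqref{energy}. For $r\ge r_0$, Poincar\'e's inequality gives $\Phi_x(r)\le C(\Phi_x(r_0)+\|\nabla u\|_{L^p(\Omega)})$.
\end{proof}

This proves Theorem \ref{apriori} for $q\ge p$.

\section{Global estimates below the natural exponent}\label{sec6}

\subsection{Spreading out the Neumann datum}

\begin{lemma}\label{bal}
Let $\psi\in W^{1,p}(\Omega)$ be $p$-harmonic with conormal derivative $h\in L^{p'}$. Let $0\le\mu\in L^{p'}(\pO)$ with $\|\mu\|_1<\sigma(\pO)$. Then there is a $p$-harmonic $z\in W^{1,p}(\Omega)$ with $z\ge\psi$ and with conormal derivative $h+\mu-\zeta$, where
\[
0\le\zeta\le1,\qquad\|\zeta\|_1=\|\mu\|_1,\qquad\sigma\{x\in\pO:z(x)\ne\psi(x)\}\le\|\mu\|_1 .
\]
\end{lemma}

\begin{proof}
If $\mu=0$, take $z=\psi$. Otherwise minimize the convex functional
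\[
\frac1p\int_\Omega|\nabla z|^p-\int_\pO(h+\mu)z+\int_\pO(z-\psi)_+
\]
over $W^{1,p}(\Omega)$. It is coercive, also along constants, because $\int h=0$ and $0<\|\mu\|_1<\sigma(\pO)$.

By the sum rule for subdifferentials, a minimizer $z$ is $p$-harmonic with conormal derivative $h+\mu-\zeta$. Here $0\le\zeta\le1$, with $\zeta=1$ where $z>\psi$ and $\zeta=0$ where $z<\psi$. Testing with $1$ gives $\int\zeta=\int\mu$.

Now test the difference of the two equations with $\varphi=(\psi-z)_+$. Since $\zeta\varphi=0$,
\[
-\int_{\{\psi>z\}}(a(\nabla z)-a(\nabla\psi))\cdot\nabla(z-\psi)\,dx=\int_\pO\mu\varphi\,d\sigma\ge0 .
\]
Both sides must vanish. So $\varphi$ is constant and $\int\mu\varphi=0$, which gives $\varphi=0$. Finally, $\sigma\{z>\psi\}\le\int\zeta$.
\end{proof}

\subsection{The Neumann problem}

Let $J(h)=\int_\pO\min\{|h|,|h|^{p'}\}\,d\sigma$.

\begin{lemma}\label{weakN}
If $u\in W^{1,p}(\Omega)$ is $p$-harmonic with conormal derivative $h\in L^{p'}$, then
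\[
\sigma\{u^\sharp>C\}\le CJ(h).
\]
\end{lemma}

\begin{proof}
We may assume $J:=J(h)<\sigma(\pO)$, since otherwise there is nothing to prove. Then $\|h\|_1\le C$. Write $h=h_1+h_2$ with $h_1=h\chi_{\{|h|\le1\}}$, so that $J=\|h_1\|_{p'}^{p'}+\|h_2\|_1$.

Apply Lemma \ref{bal} to $u$ with $\mu=h_2^-$. Apply it again to the negative of the resulting function, with $\mu=h_2^+$, and change sign once more. This produces a $p$-harmonic $v$ with conormal derivative $h_1-\zeta+\zeta'$, where $0\le\zeta,\zeta'\le1$ and $\|\zeta\|_1+\|\zeta'\|_1\le J$. The set $Z=\{x\in\pO:v(x)\ne u(x)\}$ has $\sigma(Z)\le J$. By Corollary \ref{global},
\[
\|\nabla_Tv\|_p^p\le C\|h_1-\zeta+\zeta'\|_{p'}^{p'}\le CJ .
\]
By the maximal theorem, all $x$ outside a set of measure $CJ$ satisfy
\[
x\notin Z,\qquad M(\chi_Z)(x)\le\delta_0/2,\qquad M(|h|)(x)\le2,\qquad M(|\nabla_Tv|)(x)\le1 .
\]

Fix such an $x$ at which \eqref{poin} holds for $v$. Then $|v-v(x)|\le Cr$ on $\Delta_r(x)$, except on a subset of relative measure $\delta_0/2$. Since $u=v$ off $Z$, the function $u$ satisfies \eqref{hyp} at $x$ with $b=u(x)$, $R=r_0$ and $t=C$.

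It remains to control the radii $r\ge r_0$. Let $U=(1+|u-u(x)|)^{1-\kappa/p}$. Applying \eqref{cacc} to $u-u(x)$, with $\eta=1$ and $\phi'(s)=(1+|s|)^{-\kappa}$, gives $\int_\Omega|\nabla U|^p\le C\|h\|_1\le C$. Also $U\le C$ on half of $\Delta_{r_0}(x)$. The Sobolev--Poincar\'e inequality and \eqref{gamma} give $\|u-u(x)\|_{L^\gamma(\Omega)}\le C$. So $\Phi_x(r)\le C$ for $r\ge r_0$, and Lemma \ref{point} gives $u^\sharp(x)\le C$.
\end{proof}

Apply the lemma to $u/t$. With $f=|h|^{1/(p-1)}$ we obtain
\begin{equation}\label{dist}
\sigma\{u^\sharp>Ct\}\le C\int_\pO\min\{(f/t)^{p-1},(f/t)^p\}\,d\sigma\qquad\text{for all }t>0.
\end{equation}
In particular, the endpoint bound $\sigma\{N(\nabla u)>t\}\le Ct^{1-p}\|h\|_1$ holds. For $p-1<q<p$, multiply \eqref{dist} by $t^{q-1}$ and integrate in $t$. This gives $\|u^\sharp\|_q\le C\|f\|_q$ and completes the proof of Theorem \ref{apriori}(ii).

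\subsection{The regularity problem}

Let $u$ be the variational solution with Lipschitz trace $g$. Put $G=M(|\nabla_Tg|)$ and
\[
\Theta=\int_\pO\min\{G^{p-1},G^p\}\,d\sigma .
\]
We shall prove that
\begin{equation}\label{weakR}
\sigma\{u^\sharp>C\}\le C\Theta .
\end{equation}
By homogeneity this gives \eqref{dist} with $f=G$. Hence $\|u^\sharp\|_q\le C\|G\|_q\le C\|\nabla_Tg\|_q$ for $\max\{1,p-1\}<q<p$, which completes the proof of Theorem \ref{apriori}(i). In proving \eqref{weakR} we may assume that $\Theta$ is smaller than any fixed constant depending on $n,p,\Omega$.

\emph{Step 1: Lipschitz truncation.} The set $O=\{G>1\}$ is open in $\pO$, and $\sigma(O)\le\Theta$. By \eqref{poin}, $g$ is $C$-Lipschitz on $F=\pO\setminus O$. Let $\tilde g$ be a $C$-Lipschitz extension of $g|_F$ to $\pO$. Let $\psi$ be the variational solution with trace $\tilde g$, and let $h$ be its conormal derivative. Since $\nabla_T\tilde g=\nabla_Tg$ almost everywhere on $F$, Corollary \ref{global} gives
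\begin{equation}\label{psi}
\|\psi^\sharp\|_p^p+\|h\|_{p'}^{p'}\le C\|\nabla_T\tilde g\|_p^p\le C\Theta .
\end{equation}

\emph{Step 2: construction of a barrier.} Let $A\ge1$ be a constant, to be fixed in Step 3. Put $H=G+\psi^\sharp$ and
\[
\mu=\big(AH^{p-1}+1+|h|\big)\chi_O\in L^{p'}(\pO).
\]
By \eqref{psi} and Young's inequality, $\|\mu\|_1\le CA\Theta$. For small $\Theta$, Lemma \ref{bal} provides $z\ge\psi$ with conormal derivative $h_z=h+\mu-\zeta$. It satisfies
\begin{equation}\label{zprop}
h_z\ge AH^{p-1}\ \text{ on }O,\qquad J(h_z)\le CA\Theta,\qquad\sigma\{z\ne\psi\}\le CA\Theta .
\end{equation}

\emph{Step 3: $z\ge g$ on $\pO$.} On $F$ we have $z\ge\psi=g$. Let $x\in O$ and $r=\dist(x,F)$, and let $y\in F$ be a nearest point. Since $\Delta_r(x)\subset O$ and $\Theta$ is small, $r\le r_0$. Define
\[
m(\rho)=\operatorname*{ess\,inf}_{\Delta_\rho(x)}H,\qquad P=\int_0^rm(\rho)\,d\rho .
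\]
The function $m$ is nonincreasing and at least $1$ on $(0,r]$. So $P\ge r\,m(r)\ge r$, and $\int_0^{r/K}m\ge P/K$. We make three estimates in terms of $P$.

First, Lemma \ref{wolff}, \eqref{zprop} and $z\ge\psi$ give, for almost every $x\in O$,
\begin{equation}\label{b1}
z(x)\ge\inf_{\Omega_r(x)}\psi+cA^{1/(p-1)}P .
\end{equation}

Second, for a suitable $C$ the function $(\tilde g(x)-Cr-\psi)_+$ vanishes on $\Delta_{2r}(x)$. Extended by zero, it is a subsolution in $B_{2r}(x)$. By the local bound for subsolutions, for almost every $y_1\in\Delta_r(x)$,
\[
\tilde g(x)-\inf_{\Omega_r(x)}\psi\le Cr+C\Big(\fint_{\Omega_{2r}(x)}|\psi-\tilde g(x)|^\gamma\Big)^{1/\gamma}\le Cr\big(1+\psi^\sharp(y_1)\big).
\]
Taking the infimum over $y_1$, we get
\begin{equation}\label{b2}
\inf_{\Omega_r(x)}\psi\ge\tilde g(x)-CP .
\end{equation}

Third, summing the first bound in \eqref{poin} over dyadic radii gives $|g(x)-g_{\Delta_r(x)}|\le CP$. The second bound in \eqref{poin}, used at $y$, gives $|g_{\Delta_r(x)}-g(y)|\le Cr$. Also $|g(y)-\tilde g(x)|\le Cr$. Hence
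\begin{equation}\label{b3}
g(x)\le\tilde g(x)+CP .
\end{equation}

The constants in \eqref{b1}--\eqref{b3} do not depend on $A$. So we can fix $A=A(n,p,\Omega)$ such that $z\ge g$ almost everywhere on $O$. By the comparison principle, $z\ge u$ in $\Omega$.

\emph{Step 4: conclusion.} The same construction applied to $-u$ gives a lower barrier $\underline z\le u$. By \eqref{zprop} and Lemma \ref{weakN}, all $x$ outside a set of measure $C\Theta$ satisfy
\[
z(x)=\underline z(x)=g(x),\qquad z^\sharp(x)+\underline z^\sharp(x)\le C .
\]
At such a point, $|u-g(x)|\le|z-z(x)|+|\underline z-\underline z(x)|$ throughout $\Omega$. Thus $u^\sharp(x)\le C$, and \eqref{weakR} follows. \qed

\section{Global weighted gradient estimates for Lipschitz domains}\label{sec7}

In this section the constants, including $K$, may also depend on $\lambda$ and $\Lambda$.

\begin{lemma}\label{RH}
There is $p_1>p^\#$, depending on $n,p,L,\lambda,\Lambda$, with the following property. Let $v\in W^{1,p}(D_{Kr})$ solve the equation in \eqref{pde} with $\ff=0$ and a constant matrix $\bA$, and let $v=0$ on $\Delta_{Kr}$. Then
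\[
\Big(\fint_{D_r}|\nabla v|^{p_1}\Big)^{1/p_1}\le C\Big(\fint_{D_{Kr}}|\nabla v|^p\Big)^{1/p}.
\]
\end{lemma}

\begin{proof}
A linear change of variables reduces to $\bA=\mathbb I$. It maps $D$ to a rotated graph domain with a controlled Lipschitz constant. Take $r=1$ and normalize the right-hand side to be $1$.

Let $R=4(1+L)$. By Lemma \ref{local} with $f=0$, the function $v^\sharp_R$ is bounded in $L^{p+\varepsilon}(\Delta_R)$. So by \eqref{Nsharp}, at points $x+se_n\in D_1$ we have $|\nabla v|\le Cv_R^\sharp(x)$ and $|\nabla v|\le Cs^{-(n-1)/(p+\varepsilon)}$. By \eqref{bdry} and \eqref{int}, also $|\nabla v|\le Cs^{\alpha-1}$. With $\beta=\min\{1-\alpha,(n-1)/(p+\varepsilon)\}$ we obtain
\[
|\nabla v(x+se_n)|^{p_1}\le Cv_R^\sharp(x)^p\,s^{-\beta(p_1-p)}.
\]
This is integrable if $p_1<p+1/\beta$, and $p+1/\beta>p^\#$.
\end{proof}

Extend $\nabla u$ and $\ff$ by zero, and put $F=|\nabla u|^p$ and $G=|\ff|^p$.

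\begin{lemma}\label{comp}
For each $\tau>0$ there are $\delta>0$ and $C_\tau$ such that the following holds if $\bA$ is $(\delta,\mathfrak K)$-BMO. For every ball $B$ of radius at most $r_0/K$ there is a vector field $V$ with
\[
\fint_{2B}|\nabla u-V|^p\le\tau\fint_{KB}F+C_\tau\fint_{KB}G,\qquad\Big(\fint_{2B}|V|^{p_1}\Big)^{p/p_1}\le C\fint_{KB}F .
\]
\end{lemma}

\begin{proof}
Let $r$ be the radius of $B$. If $8B$ misses $\overline\Omega$, take $V=0$. If $8B\subset\Omega$, let $B^*=4B$. Otherwise pick $x_0\in8B\cap\pO$ and let $B^*=B_{10Kr}(x_0)$, with $K$ from Lemma \ref{RH}.

Let $u_1\in u+W_0^{1,p}(\Omega\cap2B^*)$ solve the equation with $\ff=0$. Let $v\in u_1+W^{1,p}_0(\Omega\cap B^*)$ solve it with $\ff=0$ and with $\bA$ replaced by its average $\bar\bA$ over $\Omega\cap B^*$. By minimality, the energies of $u_1$ and $v$ are at most $C\int_{2B^*}F$.

The vector field $\mathcal A(x,\xi)=\langle\bA\xi,\xi\rangle^{(p-2)/2}\bA\xi$ satisfies
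\[
|\xi-\xi'|^p\le\tau|\xi|^p+C_\tau\big(\mathcal A(x,\xi)-\mathcal A(x,\xi')\big)\cdot(\xi-\xi'),
\]
and it changes by at most $C|\bA-\bar\bA||\xi|^{p-1}$ when $\bA$ is replaced by $\bar\bA$. Testing with $u-u_1$ and with $u_1-v$, and using Young's inequality, gives
\[
\int_{\Omega\cap B^*}|\nabla u-\nabla v|^p\le C\tau\int_{2B^*}F+C_\tau\int_{2B^*}G+C_\tau\int_{\Omega\cap B^*}|\bA-\bar\bA|^{p'}|\nabla u_1|^p .
\]
By H\"older's inequality, \eqref{bdry} and the boundedness of $\bA$, the last integral is at most $C\delta^\theta\int_{2B^*}F$ for some $\theta>0$. Choose $\delta$ small, rename $\tau$, and take $V=\nabla v\,\chi_\Omega$. The bound for $V$ follows from Lemma \ref{RH} or from \eqref{int}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmW}]
Fix $p_0\in(p^\#,p_1)$. Since $w\in A_{q/p}$, we have $\ff\in L^p(\Omega)$, and testing with $u$ gives $\int F\le C\int G$. We may assume $F\not\equiv0$.

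Let $O_t=\{\mm F>t\}$ and $t_0=C_0\int F$. If $C_0$ is large and $t\ge t_0$, then $O_t$ lies in a fixed ball $B_0\supset\Omega$, and its Whitney cubes are small enough for Lemma \ref{comp}. Let $Q$ be such a cube and $B$ the ball circumscribed about it. Then $\fint_{KB}F\le Ct$, and $\mm F\le\max\{\mm(F\chi_{2B}),Ct\}$ on $Q$.

Suppose $Q$ contains a point where $\mm G\le\tau't$. For large $b$, Lemma \ref{comp} and the weak type $(1,1)$ and $L^{p_1/p}$ bounds for $\mm$ give
\[
|Q\cap O_{bt}|\le C\big(\tau+C_\tau\tau'+b^{-p_1/p}\big)|Q| .
\]
Since $w\in RH_{(p_0/q)'}$, we have $w(S)\le C(|S|/|Q|)^{q/p_0}w(Q)$ for $S\subset Q$. As $p_1>p_0$, we can choose first $b$, then $\tau$ (which fixes $\delta$), and then $\tau'$, so that $w(Q\cap O_{bt})\le\frac12b^{-q/p}w(Q)$. Summing over the cubes,
\[
w(O_{bt})\le\tfrac12b^{-q/p}w(O_t)+w\{\mm G>\tau't\}\qquad\text{for }t\ge t_0 .
\]
Multiply by $t^{q/p-1}$, integrate over $(t_0,T)$, absorb the first term on the right, and let $T\to\infty$. This yields
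\[
\int_\Omega F^{q/p}w\le Ct_0^{q/p}w(B_0)+C\int_{\RR^n}(\mm G)^{q/p}w .
\]
Finally, $t_0\le C\inf_{B_0}\mm G$, and $\mm$ is bounded on $L^{q/p}_w$. This proves \eqref{wcz}.
\end{proof}

\appendix
\section{Sharpness of the exponents: proof of Theorem \ref{thmS}}\label{app}

We use positive homogeneous $p$-harmonic functions $U=|x|^\beta\phi(x/|x|)$ that vanish on the boundary of a circular cone. Their gradients are bounded by $C|x|^{\beta-1}$. In the plane, every $\beta\in(1-1/p,1)$ occurs for some sector of opening less than $2\pi$ \cite{Ar,Kr}. In $\RR^n$ with $p>n-1$, the degree $\beta$ tends to $1-(n-1)/p$ as the complement of the cone shrinks to a ray \cite{ALV}.

\paragraph{Part (i).} Choose a planar sector with $\beta=1-1/q$, and let $S$ be its intersection with the unit disc. Let $\Omega=S\times(0,1)^{n-2}$, $u=U(x_1,x_2)$ and $\varrho=|(x_1,x_2)|$.

On the two faces that meet along $\{\varrho=0\}$, the trace of $u$ vanishes and $N(\nabla u)\approx\varrho^{-1/q}$. On the other faces $N(\nabla u)\le C\varrho^{-1/q}$, and this function is in $L^q$ there. So the trace is in $W^{1,q}(\pO)$, while $N(\nabla u)\in L^p\setminus L^q$. By uniqueness in the class $N(\nabla u)\in L^{p-1}$, there is no solution with $N(\nabla u)\in L^q$.

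For the Neumann problem, take a $p'$-harmonic $U$ of degree $1-(p-1)/q$, and define $u$ by $\nabla u=|\nabla U|^{p'-2}\nabla^\perp U$. Then $a(\nabla u)=\nabla^\perp U$, so $u$ is $p$-harmonic and its conormal derivative vanishes on the two faces. Again $N(\nabla u)\approx\varrho^{-1/q}$ on them, and the same argument applies.

\paragraph{Part (ii).} Let $h$ be bounded with mean zero. Suppose that $h^+$ has mass $1$ and is supported in $\Delta_\rho(x_0)$, and that $h^-$ vanishes on $\Delta_{2r_0}(x_0)$. For $\rho<r<r_0$, testing with a cutoff and using Fubini's theorem gives
\[
1\le\frac Cr\int_{\Omega_{2r}(x_0)\setminus\Omega_r(x_0)}|\nabla u|^{p-1}\le C\int_{\Delta_{Cr}(x_0)\setminus\Delta_{r/C}(x_0)}N(\nabla u)^{p-1}.
\]
Summing over dyadic $r$ gives $\|N(\nabla u)\|_{p-1}^{p-1}\ge c\log(r_0/\rho)$, whereas $\|h\|_1=2$.

\paragraph{Part (iii), $p>n-1$.} Here $p^\#=np/(n-1)$. Choose a cone with $(1-\beta)q>n$ and $\beta>1-n/p$, and let $\Omega$ be its intersection with $B_2$. Put $u=\eta U$, where $\eta\in C_c^\infty(B_2)$ equals $1$ on $B_1$. Then $u$ solves \eqref{pde} with $a(\ff)=a(\nabla u)-a(\nabla U)$, which is bounded. But $\nabla u\notin L^q(\Omega)$.

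\paragraph{Part (iii), $p\le n-1$.} Here $p^\#=p+1$. If $p<n-1$, choose $0<s<n-1-p$ with $n-s<q$, and let $E$ be an Ahlfors $s$-regular Cantor set in the unit ball of $\RR^{n-1}$. If $p=n-1$, take $s=0$ and $E=\{0\}$. For large $L$ let
\[
\Omega=\{x:\ |x'|<5,\ -L\dist(x',E)<x_n<5\}.
\]
Let $u\in W_0^{1,p}(\Omega)$ be the positive solution of $-\Delta_pu=1$. This is \eqref{pde} with $a(\ff)=-x/n$.

For $y\in E\times\{0\}$ and $0<r\le1$, let $Z$ be the image of $\overline{B_{2r}(y)}\setminus\Omega$ under $x\mapsto(x-y)/r$. It lies in $\{x_n\le0\}$ and is covered by $CL^s$ vertical cylinders of radius $C/L$. Hence there are cutoffs $0\le\chi\le1$, equal to $1$ on $Z$ and to $0$ for $x_n\ge1/2$, such that $\|\chi\|_{W^{1,p}(B_2)}\to0$ as $L\to\infty$, uniformly in $y$ and $r$. Indeed, for $p<n-1$ the standard cutoffs have energy $O(L^{s+p-n+1})$, and for $p=n-1$ one uses a logarithmic cutoff.

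Let $W$ minimize the $p$-energy among functions in $W_0^{1,p}(B_2)$ that equal $1$ on $\overline{B_{1/4}(e_n)}$. Let $W_Z$ be the minimizer under the further constraint of vanishing on $Z$. The function $W$ is Lipschitz, and $W\ge2c_0$ on $B_{1/2}$ for some $c_0=c_0(n,p)\in(0,1)$. Since $(1-\chi)W$ is admissible for $W_Z$, uniform convexity gives $W_Z\to W$ in $W^{1,p}$ as $L\to\infty$.

Fix $\theta<1/4$ so small that the number $\beta$ defined by $\theta^\beta=c_0$ satisfies $(1-\beta)q>n-s$. The function $W_Z$ is $p$-harmonic in $B_\theta(\theta e_n)$. So by \eqref{int}, $W_Z\ge c_0$ on $B_{\theta/4}(\theta e_n)$ once $L$ is large. Comparing $u$ with a multiple of the rescaled $W_Z$ gives
\[
\inf_{B_{\theta r/4}(y+\theta re_n)}u\ \ge\ \theta^\beta\inf_{B_{r/4}(y+re_n)}u .
\]
By iteration, $u\ge cr^\beta$ on $B_{r/4}(y+re_n)$ for all $y\in E\times\{0\}$ and $r=\theta^k$. At least $cr^{-s}$ of these balls are disjoint, and $d\le2r$ on each of them. Therefore
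\[
\int_\Omega(u/d)^q\ge c\,r^{\,n-s-(1-\beta)q}\to\infty\qquad\text{as }k\to\infty .
\]
By Hardy's inequality in the Lipschitz domain $\Omega$, it follows that $\nabla u\notin L^q(\Omega)$. \qed

\end{document}
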